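\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{subsection}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\wtr}{\widetilde{r}}
\newcommand{\wv}{{\widetilde{v}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
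\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\WD}{WD}

\begin{document}

\title[Symmetric powers and connectedness]{Symmetric power functoriality and connectedness of Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Newton and Thorne proved that every symmetric power of a non-CM cuspidal eigenform is automorphic. We give a short proof that starts from a single example in each degree.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\pi$ be a cuspidal automorphic representation of $\GL_2$ over a number field. One says that $\Sym^n \pi$ exists if some automorphic representation of $\GL_{n+1}$ has, at every place, the Langlands parameter obtained by composing that of $\pi$ with $\Sym^n$. The purpose of this paper is to simplify the proof of the following theorem of Newton and Thorne \cite{NT21b}.

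\begin{introthm}\label{thm_main}
If $\pi$ is a non-CM, regular algebraic, cuspidal automorphic representation of $\GL_2(\bA_\bQ)$ and $n \geq 1$, then $\Sym^n \pi$ exists and is regular algebraic and cuspidal.
\end{introthm}

We know of two earlier proofs. The original one has three stages. The first produces one example for each $n$, from a congruence to a theta series, by level raising and the automorphy lifting theorem of \cite{ANT20} (see \cite[\S\S 4--7]{NT21a}). The second reaches all $\pi$ without supercuspidal components, using analytic continuation on eigenvarieties and the Buzzard--Kilford description of the $2$-adic eigencurve \cite[\S\S 2, 3, 8]{NT21a}. The third, which is the subject of \cite{NT21b}, removes the supercuspidal primes one at a time. It rests on simultaneous Taylor--Wiles--Kisin patching for two groups, with a separate argument at the prime $2$. The other proof \cite{NT22}, which also covers Hilbert modular forms, is an induction on $n$. Besides level raising and \cite{ANT20}, it requires new cases of tensor product functoriality, obtained from a lifting theorem modelled on that of \cite{NT21b}.

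We keep only the first stage of the original proof, and quote its outcome.

\begin{introthm}[Newton--Thorne]\label{thm_seed}
For each $n \geq 1$, the conclusion of Theorem \ref{thm_main} holds for at least one $\pi$.
\end{introthm}

This is contained in \cite[Theorem E]{NT21a}, where the example is even arranged to have level $1$; we need no information about its level or weight. The second and third stages are replaced by a direct proof of the following statement.

\begin{introthm}\label{thm_one_all}
Fix $n \geq 1$. If the conclusion of Theorem \ref{thm_main} holds for one $\pi$, then it holds for all $\pi$.
\end{introthm}

Our strategy is as follows. Using soluble base change and congruences modulo large primes, we move any two forms into one space of automorphic forms on a definite quaternion algebra. All forms in this space are Steinberg above the primes $p \leq 2n+4$, and all their residual representations have large image. The Hecke algebra of the space has connected spectrum, essentially because an orthogonal projection with integral entries is diagonal. The two forms are therefore joined by a chain of congruences. We have no control over the moduli, but need none: large primes are covered by \cite{BLGGT}, and small primes by a lifting theorem for forms which are Steinberg above $p$ (Theorem \ref{thm_lifting}).

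That theorem is proved without patching, in the same way for all $p$. We join the two congruent $2$-dimensional Galois representations by a family over $B/\fm_B^N$, where $B$ is an explicit domain and $N$ is arbitrary. The vanishing of an adjoint Selmer group bounds a Fitting ideal, and an element of this ideal spreads a Hecke eigenvector from one end of the family along its whole length. Krull's intersection theorem then forces the other end to be automorphic.

Several of the ideas have earlier sources. Connectedness of the Hecke algebra in prime level is a theorem of Mazur \cite[II.10]{Maz77}. Dieulefait \cite{Die15} used chains of congruences to prove cases of functoriality, and Dieulefait and Pacetti \cite{DP15} proposed to obtain such chains from Mazur's argument, but could not ensure that a lifting theorem applies at every link. We achieve this by proving connectedness with a fixed supercuspidal type. The use of such `good dihedral' types is due to Khare and Wintenberger \cite{KW09a}. They are added to two forms at once in \cite{DP15}, and are used to control all residual characteristics in \cite{DZ18, NT22}. The principle behind Theorem \ref{thm_lifting}, that adjoint Selmer vanishing can substitute for residual irreducibility of the symmetric power, is the main idea of \cite{NT21b}; our contribution there is the method of proof. Removing obstructions by auxiliary primes goes back to Ramakrishna \cite{Ram02}, and was used by Khare \cite{Kha03} to avoid patching in another way. Letting the determinant vary, which matters when $p = 2$, is a device from \cite{Kis09, KW09b}.

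Apart from Theorem \ref{thm_seed} and standard facts about automorphic forms and their Galois representations, the substantial results that we quote are the main theorem of \cite{NT23}, \cite[Theorem 4.2.1]{BLGGT} and \cite[Corollary 3.1.7]{Gee11}. Each is stated where it is used, and each is also an input to \cite{NT21b}. We use no result of \cite{NT21b} itself.

\textbf{Notation.} We write $G_F$ for the absolute Galois group of $F$ and $\epsilon$ for the $p$-adic cyclotomic character, of Hodge--Tate weight $-1$. At a finite place $v$ we write $\varpi_v$, $k(v)$, $q_v$, $I_v$ and $\Frob_v$ for a uniformizer, the residue field, its order, the inertia group and a geometric Frobenius element. The Artin map $\Art$ sends $\varpi_v$ to $\Frob_v$, and $\rec^T(\sigma) = \rec(\sigma \otimes |\cdot|^{(1-n)/2})$ is the Tate normalisation of the local Langlands correspondence for $\GL_n$. The letter $\iota$ denotes an isomorphism $\overline{\bQ}_p \to \bC$. A regular algebraic, cuspidal, polarizable $\Pi$ has a Galois representation $r_{\Pi, \iota}$, compatible with $\rec^T$ at all finite places (\cite[Theorem 2.1.1]{BLGGT}, \cite{Car14}), with semisimplified reduction $\rbar_{\Pi, \iota}$. We call such Galois representations automorphic. RACSDC means regular algebraic, conjugate self-dual and cuspidal.

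From now on we fix $n \geq 2$ and study $\Sym^{n-1}$. A \emph{form} over a totally real field $F$ is a non-CM, regular algebraic, cuspidal automorphic representation $\pi$ of $\GL_2(\bA_F)$. It has weight $k$ if all Hodge--Tate weights of $r_{\pi, \iota}$ are $\{0, k-1\}$. In weight $2$, the central character is trivial exactly when $\det r_{\pi, \iota} = \epsilon^{-1}$. The representation $\Sym^{n-1} r_{\pi, \iota}$ is irreducible on every open subgroup. By local-global compatibility, it is automorphic (for one, or all, $\iota$) if and only if $\Sym^{n-1}\pi$ exists and is regular algebraic and cuspidal; below, `exists' always has this meaning. This property is unaffected by soluble totally real base change, and the automorphy may also be tested over a CM quadratic extension (\cite[Lemma 2.2.2]{BLGGT}, \cite[Lemma 1.5]{BLGHT}). Soluble totally real extensions with finitely many prescribed Galois completions exist by \cite[Lemma 4.1.2]{CHT08}.

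We call $\rbar : G_F \to \GL_2(\overline{\bF}_p)$ \emph{large} if its projective image is conjugate to $\PSL_2(\bF_{p^a})$ or $\PGL_2(\bF_{p^a})$ for some $p^a > 2n+1$. The commutator subgroup of its image is then conjugate to the perfect group $\SL_2(\bF_{p^a})$, so largeness survives soluble base change. For a given form $\pi$, the representations $\rbar_{\pi, \iota}$ are large for all but finitely many $p$ \cite[Proposition 0.1]{Dim05}.

\section{An automorphy lifting theorem for Steinberg forms}\label{sec_lifting}

Fix any prime $p$, an isomorphism $\iota : \overline{\bQ}_p \to \bC$ and a totally real field $F$. Write $S_p$ and $S_\infty$ for the sets of $p$-adic and infinite places of $F$. This section is devoted to the following result.

\begin{theorem}\label{thm_lifting}
Let $\pi, \pi'$ be forms over $F$ of weight $2$ and trivial central character, and let $\Sigma \supset S_p$ be a finite set of finite places. Assume that:
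\begin{enumerate}
\item $\pi_v$ and $\pi'_v$ are the Steinberg representation for $v \in \Sigma$, and are unramified at the other finite places.
\item $\rbar_{\pi, \iota}$ and $\rbar_{\pi', \iota}$ are isomorphic and large.
\item $\Sym^{n-1} \pi'$ exists.
\end{enumerate}
Then $\Sym^{n-1} \pi$ exists.
\end{theorem}

We first make some choices. Take an imaginary quadratic field $K_0$ in which the primes below $\Sigma$ split. Replace $F$ by its compositum with a real quadratic field that has the same completions as $K_0$ at the primes ramified in $K_0$. Then $K = FK_0$ is unramified over $F$ at all finite places. Choose a finite set $S \supsetneq \Sigma$ of places split in $K$, such that the places above $S$ generate the class group of $K$. Taking norms, we see that $S$ generates the class group of $F$. For each place $v$ split in $K$, fix a place $\wv$ above it. We write $G_{F, S}$ and $G_{K, S}$ for the Galois groups of the maximal extensions unramified outside $S \cup S_\infty$, and $c$ for a complex conjugation.

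Let $E/\bQ_p$ be a sufficiently large finite extension, with integers $\cO$, uniformizer $\varpi$ and residue field $k$. We realise $r_{\pi, \iota}$ and $r_{\pi', \iota}$ as homomorphisms $r, r' : G_{F, S} \to \GL_2(\cO)$ with the same reduction $\rbar$. We can assume that $\rbar(G_F)$ has commutator subgroup $\Gamma = \SL_2(\bF_{p^a})$ and that all its elements have their eigenvalues in $k$. Put
\[ \rho = \Sym^{n-1} r|_{G_K}, \qquad \rho' = \Sym^{n-1} r'|_{G_K}. \]
By hypothesis $\rho' \cong r_{\Pi', \iota}$ for a RACSDC representation $\Pi'$, which is Steinberg above $\Sigma$ and unramified elsewhere. It suffices to prove that $\rho$ is automorphic.

Our first task is to join $r$ to $r'$. Let $\cO\langle u \rangle$ be the $\varpi$-adic completion of $\cO[u]$, and let $B$ be the image of
\[ \cO \llbracket X_1, X_2, X_3 \rrbracket \to \cO\langle u \rangle, \qquad X_i \mapsto \varpi u^i. \]
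This is a complete Noetherian local domain with residue field $k$. Evaluation at $u = 0$ and $u = 1$ gives maps $x, x' : B \to \cO$, and $(x, x') : B \to \cO \times_k \cO$ is surjective. For $N \geq 1$ put $B_N = B/\fm_B^N$; the induced maps $B_N \to \cO/\varpi^N$ are again called $x, x'$.

\begin{lemma}\label{lem_local_family}
For each $v \in S \cup S_\infty$ there is a continuous representation $\wtr_v : G_{F_v} \to \GL_2(B)$ of determinant $\epsilon^{-1}$ that specializes to $r|_{G_{F_v}}$ at $x$ and to $r'|_{G_{F_v}}$ at $x'$. For $v \in \Sigma$ it is $\GL_2(\cO[u])$-conjugate to a representation of the shape $\left( \begin{smallmatrix} 1 & \ast \\ 0 & \epsilon^{-1} \end{smallmatrix} \right)$.
\end{lemma}

\begin{proof}
For $v \in S - \Sigma$, take $\wtr_v$ unramified, with $\wtr_v(\Frob_v)$ any lift of the pair $(r(\Frob_v), r'(\Frob_v))$ of determinant $q_v$.

For $v \in \Sigma \cup S_\infty$, the groups $r(G_{F_v})$ and $r'(G_{F_v})$ fix primitive vectors $e$ and $e'$ of $\cO^2$, respectively. After scaling these, we can find a linear form $\cO^2 \to \cO$ equal to $1$ on both. Let $f$ generate its kernel, so that $e' = e + bf$ with $b \in \cO$. Work in the basis $e, f$ and put $g(u) = \left( \begin{smallmatrix} 1 & 0 \\ bu & 1 \end{smallmatrix} \right)$. On $G_{F_v}$, both $r$ and $r'' = g(1)^{-1} r' g(1)$ have the shape in the statement, so
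\[ \wtr_v = g(u) \big( (1-u) r + u r'' \big) g(u)^{-1} \]
is a homomorphism with the required specializations. Its entries have degree at most $3$ in $u$. To see that they lie in $B$, we check that they are constant modulo $\varpi$. This is clear if $\rbar|_{G_{F_v}}$ is trivial. Otherwise $\rbar(G_{F_v})$ fixes only a line, so $b \equiv 0$ and $r'' \equiv r$ modulo $\varpi$.
\end{proof}

By a \emph{Taylor--Wiles set} we mean a finite set $Q$ of finite places $v \notin S$, split in $K$, such that $q_v \equiv 1 \bmod p$ and the ratio of the eigenvalues $\alpha_v, \beta_v$ of $\rbar(\Frob_v)$ has order at least $n$. At such a place, every lift of $\rbar|_{G_{F_v}}$ is a sum of two tame characters (the proof of \cite[Lemma 2.44]{DDT} applies for all $p$). For a finite $G_{F, S}$-module $X$, put
\[ \Sel_Q(X) = \ker \Big( H^1(G_{F, S}, X) \to \bigoplus_{v \in Q} H^1(F_v, X) \Big). \]
We write $\ad = M_2(k)$ for the adjoint representation of $\rbar$, and $k \subset \ad$ for the scalars.

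\begin{lemma}\label{lem_primes}
Let $m \geq 1$, and let $K_m$ be obtained from $K$ by adjoining all $p^m$th roots of all $S$-units of $K$. There is a Taylor--Wiles set $Q$ of places split completely in $K_m$ such that $\Sel_Q(k(1)) \to \Sel_Q(\ad(1))$ is surjective.
\end{lemma}

\begin{proof}
Since $S$ generates the class group, $H^1(G_{F, S}, k(1)) = \cO_{F, S}^\times \otimes k$, and all these classes vanish at any place split in $K_m$. The group $H^1(G_{F, S}, \ad(1))$ is finite. It is therefore enough to find, for each class $\phi$ in it which does not come from $H^1(G_{F, S}, k(1))$, one place of the required kind at which $\phi$ is non-zero.

Let $L_0$ be the compositum of $K_m$ and the fixed field of $\rbar^{-1}(\Gamma)$. It is soluble over $F$ and contains $\zeta_{p^m}$, and $\rbar(G_{L_0}) = \Gamma$. Let $L/L_0$ be the extension cut out by $\rbar$. We have $\ad^\Gamma = k$, and $H^1(\Gamma, \ad) = 0$ because $p^a > 5$ (\cite[Lemma 2.48]{DDT}, \cite[Lemma 42]{Dic01}). If $\phi|_{G_L}$ were zero, then by inflation-restriction $\phi$ would come from $H^1(L_0/F, k(1))$. Thus $\phi(G_L)$ spans a non-zero $\Gamma$-stable subspace of $\ad$.

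Choose $\gamma \in G_{L_0}$ with $\rbar(\gamma) = \diag(z, z^{-1})$, where $z$ generates $\bF_{p^a}^\times$; the order of $z^2$ exceeds $n$. The space $(\gamma - 1)\ad$ consists of the matrices with zero diagonal. Conjugating by elementary matrices shows that it contains no non-zero $\Gamma$-stable subspace. After multiplying $\gamma$ by an element of $G_L$, we can therefore assume that $\phi(\gamma) \notin (\gamma - 1)\ad$. By the Chebotarev density theorem, there is a place outside $S$ with Frobenius $\gamma$ in the extension of $L$ cut out by $\phi$. This place will do.
\end{proof}

\begin{proposition}\label{prop_family}
For each $N \geq 1$ there are a Taylor--Wiles set $Q$ and a continuous representation $\wtr : G_{K, S \cup Q} \to \GL_2(B_N)$ such that:
\begin{enumerate}
\item $\wtr$ specializes to $r|_{G_K} \bmod \varpi^N$ at $x$ and to $r'|_{G_K} \bmod \varpi^N$ at $x'$.
\item $\wtr^c \cong \wtr^\vee \otimes \epsilon^{-1}$.
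\item For $v \in S_p$, the restriction $\wtr|_{G_{K_\wv}}$ is conjugate to $\wtr_v \bmod \fm_B^N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $m \geq 1$ such that $p^m$ kills $1 + \fm_{B_N}$, and take $Q$ as in Lemma \ref{lem_primes}. Let $L$ be $F$ or $K$. The $S$-class group of $L$ is trivial, and its $S$-units are $p^m$th powers at the places above $Q$. Class field theory thus gives the following.
\begin{itemize}
\item[$(\ast)$] Let $Y$ be a finite abelian group killed by $p^m$. Restriction to inertia identifies the homomorphisms $G_{L, S \cup Q} \to Y$ trivial on all decomposition groups above $S \cup S_\infty$ with the homomorphisms $\prod_{w | Q} k(w)^\times \to Y$.
\end{itemize}
Each $k(w)^\times$ is cyclic of order divisible by $p^m$, so these homomorphisms lift along surjections between such groups $Y$.

For a quotient $A$ of $B_N$, consider tuples $(s, (h_v)_{v \in S \cup S_\infty})$, where $s : G_{F, S \cup Q} \to \GL_2(A)$ lifts $\rbar$, $h_v \in 1 + M_2(\fm_A)$, and $h_v s|_{G_{F_v}} h_v^{-1} = \wtr_v$ over $A$. We impose no global condition on $\det s$. Over $A_0 = \cO/\varpi^N \times_k \cO/\varpi^N$ we have the tuple $s = (r, r')$, $h_v = 1$. To lift it to $B_N$, it is enough to show that every tuple lifts along a surjection $A' \to A$ of quotients of $B_N$ with kernel of length one.

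For a finite $k[G_{F, S}]$-module $X$, let $H^2_S(X)$ be the cohomology of $G_{F, S \cup Q}$ relative to the decomposition groups at $S \cup S_\infty$. A class is represented by a $2$-cocycle together with a $1$-cochain trivializing it on each of these groups. Poitou--Tate duality identifies
\[ \Ob(X) = \ker \Big( H^2_S(X) \to \bigoplus_{v \in Q} H^2(F_v, X) \Big) \]
with the dual of $\Sel_Q(X^\vee(1))$, functorially in $X$. The trace $\ad \to k$ is dual to the inclusion $k \to \ad$, so by Lemma \ref{lem_primes} it induces an injection $\Ob(\ad) \to \Ob(k)$.

Set-theoretic lifts of $s$ and the $h_v$ define in the usual way a class in $H^2_S(\ad)$, which vanishes exactly when the tuple lifts to $A'$. At $v \in Q$, the representation $s$ is a sum of two tame characters, and these lift because $p^m$ divides $q_v - 1$. So the class lies in $\Ob(\ad)$. Its trace is the obstruction to lifting $\epsilon \det s$ to a character trivial at the places of $S \cup S_\infty$, and this is zero by $(\ast)$. Hence the class is zero.

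We thus obtain $s$ over $B_N$. Put $\delta = \epsilon \det s$. By $(\ast)$ there is a character $\mu : G_{K, S \cup Q} \to 1 + \fm_{B_N}$, trivial at the places above $S$, which for each $v \in Q$ agrees with $\delta$ on $I_\wv$ and is unramified at $\wv^c$. The uniqueness in $(\ast)$ shows that $\mu \mu^c = \delta|_{G_K}$ and that $\mu$ becomes trivial over $A_0$. As $s^\vee \otimes \epsilon^{-1} \cong s \otimes \delta^{-1}$, the representation $\wtr = s|_{G_K} \otimes \mu^{-1}$ has all three properties.
\end{proof}

We next introduce pseudodeformation rings, using the determinants of \cite{Che14}. Recall that if $D$ is a determinant of a group $\mathcal{G}$ over a ring $A$, then $\ker D$ is the two-sided ideal of those $\xi \in A[\mathcal{G}]$ such that $D(1 + \xi\eta) = 1$ for every element $\eta$ of the group ring with indeterminate coefficients. The determinant factors through $A[\mathcal{G}]/\ker D$. The condition $\xi \in \ker D$ amounts to the vanishing of certain elements of $A$. It holds if $\xi$ acts as zero in a representation, over a ring containing $A$, with determinant $D$.

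The determinant of $\Sym^{n-1} \rbar|_{G_{K, S}}$ has a Noetherian universal deformation $\cO$-algebra $R_S$ \cite[Propositions 3.3 and 3.7]{Che14}. Let $P$ be the largest quotient of $R_S$ over which the universal determinant $D$ satisfies:
\begin{itemize}
\item[(a)] $D^c = D^\vee \otimes \epsilon^{1-n}$.
\item[(b)] For all $v \in S_p$ and $\tau_1, \dots, \tau_n \in I_\wv$,
\[ (\tau_1 - 1)(\tau_2 - \epsilon^{-1}(\tau_2)) \cdots (\tau_n - \epsilon^{1-n}(\tau_n)) \in \ker D. \]
\end{itemize}
The product in (b) acts as zero in any representation in which $I_\wv$ is upper triangular with diagonal $1, \epsilon^{-1}, \dots, \epsilon^{1-n}$. Hence $\rho$ and $\rho'$ define homomorphisms $y, y' : P \to \cO$. Let $\fp' = \ker y'$.

\begin{lemma}\label{lem_cotangent}
The $\cO$-module $\fp'/(\fp')^2$ has finite length.
\end{lemma}

\begin{proof}
We use \cite[Theorem A]{NT23}, in the following case noted in the introduction to that paper: if $\Pi'$ is RACSDC and has a Steinberg local component, then $H^1_f(F, \ad r_{\Pi', \iota}) = 0$. Here the conjugate self-duality is used to extend the adjoint action to $G_F$. The local components of $\Pi'$ are generic, so the local conditions $H^1_f$ and $H^1_g$ coincide \cite[\S 1]{NT23}. Thus a class in $H^1(G_{F, S}, \ad \rho')$ is zero as soon as the corresponding self-extension of $\rho'$ is de Rham at $\wv$ for each $v \in S_p$.

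If the lemma is false, then $y'$ has a non-constant continuous lift $P \to E[X]/(X^2)$. Since $\rho'$ is absolutely irreducible over $E$, this lift is the determinant of a deformation $W$ of $\rho'$ to $E[X]/(X^2)$, unique up to isomorphism \cite[Theorem 2.22]{Che14}. By (a), the class of $W$ is invariant under $\Gal(K/F)$, so it belongs to $H^1(G_{F, S}, \ad \rho')$.

The group ring surjects onto the endomorphism ring of $W$, so the products in (b) act as zero on $W$. Fix $v \in S_p$. Put $W_n = W$, and let $W_{i-1}$ be the span of the spaces $(\tau - \epsilon^{1-i}(\tau)) W_i$ for $\tau \in I_\wv$. This is a $G_{K_\wv}$-stable filtration with $W_0 = 0$, and $I_\wv$ acts on $W_i/W_{i-1}$ by $\epsilon^{1-i}$. A representation with such a filtration is semistable \cite{PR94}. So $W$ is the trivial deformation, which is a contradiction.
\end{proof}

Now let $Q$ be a Taylor--Wiles set. Let $\Delta_Q$ be the maximal $p$-power quotient of $\prod_{v \in Q} (k(v)^\times)^n$, and let $\Lambda_Q = \cO[\Delta_Q]$, with augmentation ideal $\fa$. The Artin map gives tautological characters $\chi_{v, i} : I_\wv \to \Lambda_Q^\times$ for $v \in Q$ and $1 \leq i \leq n$. Over $R_{S \cup Q}$, the characteristic polynomial of $\Frob_\wv$ has unique roots $a_{v, i}$ lifting the distinct elements $\alpha_v^{n-i}\beta_v^{i-1}$. Define elements of the group ring by
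\[ e_{v, i} = \prod_{j \neq i} \frac{\Frob_\wv - a_{v, j}}{a_{v, i} - a_{v, j}}; \qquad \text{then } \sum_{i=1}^n e_{v, i} = 1. \]
Let $P_Q$ be the largest quotient of $R_{S \cup Q} \otimes_\cO \Lambda_Q$ over which (a) and (b) hold, together with:
\begin{itemize}
\item[(c)] For all $v \in Q$ and $\tau \in I_\wv$, we have $\tau - \sum_i \chi_{v, i}(\tau) e_{v, i} \in \ker D$.
\end{itemize}
Condition (c) holds for a representation whose restriction to $G_{K_\wv}$ is a sum of characters $\psi_i$ with $\psi_i(\Frob_\wv) = a_{v, i}$ and $\psi_i|_{I_\wv} = \chi_{v, i}$. Modulo $\fa$, it says that $\tau - 1 \in \ker D$, so $D$ is unramified at $\wv$ and, by (a), at $\wv^c$. Therefore $P_Q/\fa P_Q = P$.

To construct modules over these rings we use the unitary group $G$ over $\cO_F$ attached to $K/F$ and the Hermitian form $\sum_{i=1}^n z_i z_i^c$. It is compact at infinity and quasi-split at all finite places, and $G(F_v) \cong \GL_n(K_w)$ when $v = ww^c$ splits. We consider only automorphic representations $\sigma$ of $G$ with $\sigma_\infty$ trivial, viewed over $\overline{\bQ}_p$ by means of $\iota$. We need two consequences of \cite[Corollaire 5.3, Th\'eor\`eme 5.4]{Lab11}; see also \cite[\S 1]{NT21a}.
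\begin{itemize}
\item $\Pi'$ descends to a representation $\sigma'$ of $G$, which has the same components at split places and is $G(\cO_{F_v})$-spherical for $v \notin S$.
\item Every $\sigma$ has a semisimple representation $r_\sigma : G_K \to \GL_n(\overline{\bQ}_p)$ with $r_\sigma^c \cong r_\sigma^\vee \otimes \epsilon^{1-n}$. It is de Rham with Hodge--Tate weights $0, \dots, n-1$, and is unramified above the places $v \nmid p$ where $\sigma$ is spherical. At every split place $v = ww^c$ we have $\WD(r_\sigma|_{G_{K_w}})^{ss} \cong \rec^T(\sigma_v)^{ss}$. If $r_\sigma$ is irreducible, then it is automorphic.
\end{itemize}

We also recall a local fact. Let $\Iw_\wv$ be the upper triangular Iwahori subgroup of $\GL_n(K_\wv)$. Let $U_\wv^{(i)}$ be the double coset operator of $\diag(\varpi_v 1_i, 1_{n-i})$, acting on the vectors fixed by the kernel of $\Iw_\wv \to (k(v)^\times)^n$. Suppose that $\sigma_v$ contains a non-zero such vector on which $(k(v)^\times)^n$ acts by $(\chi_1, \dots, \chi_n)$ and $U_\wv^{(i)}$ acts by $u_i$, and put $u_0 = 1$. Then the theory of the Jacquet module gives $\rec^T(\sigma_v)^{ss} = \psi_1 \oplus \dots \oplus \psi_n$, where
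\begin{equation}\label{eqn_jacquet}
\psi_i \circ \Art|_{\cO_{F_v}^\times} = \chi_i, \qquad \psi_i(\Frob_\wv) = q_v^{i-1} u_i/u_{i-1}.
\end{equation}
The Iwahori-fixed line of the Steinberg representation has all $u_i = 1$. In an irreducible unramified principal series, every ordering of the $\psi_i$ occurs.

Define a level $V = \prod_v V_v$ as follows. Take $V_v = G(\cO_{F_v})$ for $v \notin S$ and $V_v = \Iw_\wv$ for $v \in S_p$. For $v$ in the non-empty set $S - S_p$, take $V_v$ torsion-free and small enough to fix a non-zero vector of $\sigma'_v$. Only finitely many $\sigma$ have $V$-fixed vectors. Let $Z$ be the finite set of points $P \to \overline{\bQ}_p$ which arise from $r_\sigma$ for such a $\sigma$, and let $J = \bigcap_{z \in Z} \ker z$. Note that $J$ does not depend on $Q$.

\begin{proposition}\label{prop_module}
For every Taylor--Wiles set $Q$ there is a $P_Q$-module $M$, finite free over $\Lambda_Q$, such that $M/\fa M$ is killed by $J$ and contains a non-zero vector on which $P$ acts through $y'$.
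\end{proposition}

\begin{proof}
Let $V_0 \subset V$ be obtained by replacing $V_v$ with $\Iw_\wv$ for $v \in Q$, and let $V_1 = \ker(V_0 \to \Delta_Q)$. Let $H_j$ be the module of $\cO$-valued functions on $G(F) \backslash G(\bA_F^\infty)/V_j$. The finite groups $G(F) \cap gVg^{-1}$ are trivial, since some $V_v$ is torsion-free. Hence $H_1$ is free over $\Lambda_Q$, and the trace identifies $H_1/\fa H_1$ with $H_0$.

The ring $\Lambda_Q$, the unramified Hecke operators at split places outside $S \cup Q$, and the $U_\wv^{(i)}$ for $v \in S_p \cup Q$ generate a commutative algebra acting on $H_1$. The representation $\sigma'$ supplies an eigenvector in $H_0$ with all $u_i = 1$ for $v \in S_p$, and with $\psi_i(\Frob_\wv)$ lifting $\alpha_v^{n-i}\beta_v^{i-1}$ for $v \in Q$. Its eigenvalues lie in $\cO$. Let $M$ be the localization of $H_1$ at the corresponding maximal ideal.

Consider a simultaneous eigenvector in $M \otimes_\cO \overline{\bQ}_p$ belonging to some $\sigma$, and apply (\ref{eqn_jacquet}). For $v \in S_p$ the $u_i$ are units. So $r_\sigma|_{G_{K_\wv}}$ is semistable, with Frobenius eigenvalues of the same valuations as $1, q_v, \dots, q_v^{n-1}$; that is, its Newton and Hodge polygons coincide. The sum of the first $i$ slope spaces in its filtered $(\varphi, N)$-module is then weakly admissible for each $i$. It follows that $I_\wv$ is upper triangular with diagonal $1, \epsilon^{-1}, \dots, \epsilon^{1-n}$, which gives (b).

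For $v \in Q$, the numbers $\psi_i(\Frob_\wv)$ have distinct reductions and $q_v \equiv 1 \bmod p$, so no ratio of two of them is $1$ or $q_v$. Therefore $r_\sigma|_{G_{K_\wv}} = \bigoplus_i \psi_i$, which gives (c), and $\sigma_v$ is an irreducible principal series. If $\Delta_Q$ acts trivially on the eigenvector, then these principal series are unramified, and $\sigma$ has $V$-fixed vectors.

Let $\bT$ be the $\Lambda_Q$-algebra of endomorphisms of $M$ generated by the unramified Hecke operators. It is local, reduced and finite flat over $\cO$, so it embeds in a product of copies of $\overline{\bQ}_p$. By the Chebotarev density theorem and \cite[Corollary 1.14]{Che14}, the determinant of the product of the corresponding representations $r_\sigma$ is defined over $\bT$. We have checked that it satisfies (a), (b) and (c), so it defines a $\Lambda_Q$-algebra map $P_Q \to \bT$. The ring $P$ acts semisimply on $(M/\fa M) \otimes_\cO \overline{\bQ}_p$, through points of $Z$, and so $J$ kills the free $\cO$-module $M/\fa M$. The eigenvector supplied by $\sigma'$ gives the last assertion.
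\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lifting}]
We will show that $y(f) = 0$ for every $f \in J$. This suffices. Indeed, $\ker y$ then contains $\ker z$ for some $z \in Z$. As $P/\ker z$ is a domain finite over $\cO$, we get $y = z$. So $\rho \cong r_\sigma$ for some $\sigma$, and $\rho$, being irreducible, is automorphic.

Let $d$ be the length of $\fp'/(\fp')^2$, and let $\fq = \ker(x : B \to \cO)$. Fix $N > d$, take $Q$ and $\wtr$ from Proposition \ref{prop_family}, and take $M$ from Proposition \ref{prop_module}. For $v \in Q$, write $\wtr|_{G_{K_\wv}} = \xi_1 \oplus \xi_2$, where $\xi_1(\Frob_\wv)$ lifts $\alpha_v$. We make $B_N$ a $\Lambda_Q$-algebra by sending $\chi_{v, i}$ to $\xi_1^{n-i}\xi_2^{i-1}|_{I_\wv}$. The determinant of $\Sym^{n-1} \wtr$ then satisfies (c), and it satisfies (a) and (b) by Proposition \ref{prop_family} and Lemma \ref{lem_local_family}. We obtain a $\Lambda_Q$-algebra map $\phi : P_Q \to B_N$ such that $x\phi$ and $x'\phi$ are induced by $y$ and $y'$ modulo $\varpi^N$.

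Let $C = P_Q \otimes_{\Lambda_Q} B_N$, and let $I$ be the kernel of $\phi \otimes 1 : C \to B_N$. Base change along $x'$ turns the decomposition $C = B_N \oplus I$ into $P/\varpi^N = \cO/\varpi^N \oplus \fp'/\varpi^N\fp'$. Regarding $\cO/\varpi^N$ as a $C$-algebra through $x' \circ (\phi \otimes 1)$, we therefore have
\[ I \otimes_C \cO/\varpi^N \cong \fp'/(\fp')^2 \otimes_\cO \cO/\varpi^N. \]
The Fitting ideal of a module annihilates it, and its formation commutes with base change. Hence there is an element $e \in C$ with $Ie = 0$ whose image in $\cO/\varpi^N$ is $\varpi^d$.

Choose $h \in M$ whose image $\overline{h} \in M/\fa M$ is a $y'$-eigenvector not divisible by $\varpi$, and put
\[ h_N = e(h \otimes 1) \in M \otimes_{\Lambda_Q} B_N. \]
This vector is killed by $I$, so $P_Q$ acts on it through $\phi$. Its specialization at $x'$ is $\varpi^d \overline{h} \bmod \varpi^N$. With respect to a $\Lambda_Q$-basis of $M$, it thus has a coordinate $b_N \in B_N$ such that $x'(b_N)$ has valuation $d$.

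Lift $f$ to $\widetilde{f} \in P_Q$ and put $g_N = \phi(\widetilde{f})$, so that $x(g_N) \equiv y(f) \bmod \varpi^N$. Since $\widetilde{f} M \subset \fa M$, we have $\widetilde{f}^j M \subset \fa^j M$ for all $j \geq 1$. Moreover $\phi(\fa) \subset \fq B_N$. Applying $\widetilde{f}^j$ to $h_N$, we find that
\[ g_N^j b_N \in \fq^j B_N \quad \text{for all } j \geq 1. \]

Finally, lift the pairs $(b_N, g_N)$ to the compact space $B^2$, and let $(b, g)$ be a limit point as $N \to \infty$. Then $x'(b)$ has valuation $d$, so $b \neq 0$, and $x(g) = y(f)$. Ideals of $B$ are closed, so $g^j b \in \fq^j$ for all $j$. If $y(f) \neq 0$, then $g$ is a unit in $B_\fq$, and $b \in \bigcap_j \fq^j B_\fq = 0$ by Krull's theorem. As $B$ is a domain, this contradicts $b \neq 0$.
\end{proof}

\section{Connecting two forms}\label{sec_connecting}

In this section we prove Theorem \ref{thm_one_all}. For forms $\pi, \pi'$, possibly over different fields, write $\pi \approx \pi'$ to mean that $\Sym^{n-1}\pi$ exists if and only if $\Sym^{n-1}\pi'$ does. The statement to be proved is then the following.

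\begin{theorem}\label{thm_equivalent}
Any two forms $\pi_1, \pi_2$ over $\bQ$ satisfy $\pi_1 \approx \pi_2$.
\end{theorem}

We start by recording two known results about congruences modulo large primes.

\begin{proposition}\label{prop_blggt}
Let $p > 2n+2$, and let $\pi, \pi'$ be forms over $F$ such that $\rbar_{\pi, \iota}$ and $\rbar_{\pi', \iota}$ are isomorphic and large. Assume that each of the two forms satisfies one of the following conditions:
\begin{enumerate}
\item It has weight $2$, and no component above $p$ is a twist of the Steinberg representation.
\item $F = \bQ$, and it is unramified at $p$ and has weight less than $p$.
\end{enumerate}
Then $\pi \approx \pi'$.
\end{proposition}

\begin{proof}
The two Galois representations are potentially diagonalizable above $p$, by \cite[Lemma 4.4.1]{GK14} or \cite[Lemma 1.4.3]{BLGGT}, and hence so are their symmetric powers. The representation $\Sym^{n-1} \rbar_{\pi, \iota}$ is irreducible on $\SL_2(\bF_p)$, because $p \geq n$. These conditions, with $p \geq 2(n+1)$, are the hypotheses of the automorphy lifting theorem \cite[Theorem 4.2.1]{BLGGT}. We apply it over a CM quadratic extension of $F$ not containing $\zeta_p$.
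\end{proof}

\begin{proposition}\label{prop_gee}
Let $p > 2n+2$, and let $\pi$ be a form over $F$ of weight $2$ and trivial central character, unramified above $p$, with $\rbar_{\pi, \iota}$ large. Let $R$ be a finite set of finite places prime to $p$, containing those where $\pi$ ramifies. For each $v \in R$, let $\rho_v$ be a lift of $\rbar_{\pi, \iota}|_{G_{F_v}}$ to characteristic zero, of determinant $\epsilon^{-1}$. Then there is a form $\pi' \approx \pi$ over $F$ of weight $2$ and trivial central character, unramified outside $R$, such that for each $v \in R$:
\begin{enumerate}
\item $r_{\pi', \iota}|_{I_v}$ and $\rho_v|_{I_v}$ have the same semisimplification.
\item If $\rho_v|_{I_v}$ is unipotent and non-trivial, then $\pi'_v$ is an unramified twist of the Steinberg representation.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[Corollary 3.1.7]{Gee11}, $\rbar_{\pi, \iota}$ has a modular lift $r_{\pi', \iota}$ of determinant $\epsilon^{-1}$, unramified outside $R$ and $p$, which lies on prescribed irreducible components of the local lifting rings. At $v \in R$ we prescribe a component containing $\rho_v$. Above $p$ we prescribe the Barsotti--Tate components containing $r_{\pi, \iota}$, so that $\pi$ itself verifies the hypothesis (ord) of that paper. The inertial type is constant on components, which gives (1). In case (2) the Frobenius eigenvalues have ratio $q_v$ on the whole component, and the claim follows because $\pi'_v$ is generic. Proposition \ref{prop_blggt} shows that $\pi' \approx \pi$.
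\end{proof}

The next two lemmas move $\pi_1$ and $\pi_2$ into a common space.

\begin{lemma}\label{lem_steinberg}
Let $\pi_1, \pi_2$ be forms over $\bQ$. There are a totally real field $F$, a finite set $T$ of primes containing all $p \leq 2n+2$, and forms $\sigma_j \approx \pi_j$ over $F$ of weight $2$ and trivial central character, such that, writing $\Sigma$ for the set of places of $F$ above $T$:
\begin{enumerate}
\item $\sigma_1$ and $\sigma_2$ are unramified twists of the Steinberg representation at each place of $\Sigma$, and are unramified elsewhere.
\item $[F : \bQ] + |\Sigma|$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
After a twist, $\pi_j$ comes from a newform of some weight $k \geq 2$ and level $N$. Suppose that $k > 2$, and let $p$ be a sufficiently large prime. The newform is congruent modulo $p$ to an eigenform of weight $2$ on $\Gamma_1(Np)$ \cite[Theorem 2.2]{Rib94}. Comparing determinants shows that the character of this eigenform is ramified at $p$, so its component at $p$ is a principal series. By Proposition \ref{prop_blggt}, we may therefore assume that both $\pi_j$ have weight $2$.

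Let $T$ consist of the primes $\leq 2n+2$ and those where some $\pi_j$ ramifies. Choose $p \notin T$ and $\iota$ such that both $\rbar_{\pi_j, \iota}$ are large. The characters $\epsilon \det r_{\pi_j, \iota}$ are even and of finite order. So there is a soluble totally real field $F$ over which these characters are trivial, and such that both $\rbar_{\pi_j, \iota}$ are trivial on $G_{F_v}$ for all $v \in \Sigma$. Passing to a totally real quadratic extension in which $\Sigma$ splits, we obtain (2).

For $v \in \Sigma$ we now have $q_v \equiv 1 \bmod p$. Let $\kappa_v$ be the Kummer cocycle of $\varpi_v$. The extension $\rho_v$ of $\epsilon^{-1}$ by $1$ defined by $p\kappa_v$ lifts the trivial representation, and is non-trivial and unipotent on inertia. Apply Proposition \ref{prop_gee} to the base changes of $\pi_1$ and $\pi_2$, with $R = \Sigma$.
\end{proof}

Let $v$ be a finite place, let $t$ be an odd prime dividing $q_v + 1$, and let $\theta : \bF_{q_v^2}^\times \to \bC^\times$ be a character of order $t$. It is trivial on $k(v)^\times$. Using the Artin map of the unramified quadratic extension $F_v'/F_v$, we also view $\theta$ as a character of $I_v$. We say that a form has \emph{type $\theta$} at $v$ if its parameter restricts to $\theta \oplus \theta^{-1}$ on $I_v$. Frobenius exchanges these two characters, so the local component is supercuspidal.

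\begin{lemma}\label{lem_dihedral}
Let $\sigma_1, \sigma_2$ be forms over $F$ of weight $2$ and trivial central character, and let $L/F$ be a finite abelian extension. Let $t \equiv 1 \bmod 4$ be a sufficiently large prime, and fix $\iota : \overline{\bQ}_t \to \bC$. Then there are infinitely many places $v$, split in $L$ and with $t \mid q_v + 1$, at which both $\rbar_{\sigma_j, \iota}|_{G_{F_v}}$ have a lift of determinant $\epsilon^{-1}$ whose restriction to $I_v$ is $\iota^{-1}(\theta \oplus \theta^{-1})$. Here $\theta$ is any character of $\bF_{q_v^2}^\times$ of order $t$.
\end{lemma}

\begin{proof}
We take $t$ unramified in $L$ and such that both $\rbar_{\sigma_j, \iota}$ are large. Let $H$ be the image of $G_F$ in the product of the two projective images, and let $H^0$ be its intersection with the product of the two groups $\PSL_2$. Then $H^0$ contains all squares and commutators of $H$, so it surjects onto both simple factors. By Goursat's lemma it is their product or the graph of an isomorphism. In either case it is perfect, and it has an element $\eta$ whose two components are involutions. Being perfect, $H^0$ lies in the image of $G_{L(\zeta_t)}$.

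Choose $\tau \in G_L$ with $\epsilon(\tau)^2 \equiv -1 \bmod t$. Multiplying $\tau^2$ by an element of $G_{L(\zeta_t)}$, we obtain an element of $G_L$ which maps to $\eta$ and on which $\epsilon \equiv -1$. By the Chebotarev density theorem, there are thus infinitely many places $v$, split in $L$ and with $q_v \equiv -1 \bmod t$, at which both $\rbar_{\sigma_j, \iota}$ are unramified with Frobenius eigenvalues $1$ and $-1$. For the lift, induce from $G_{F_v'}$ the character corresponding to $\iota^{-1}\theta$ on units and to $\varpi_v \mapsto -q_v$. This character is residually trivial, and its induction has determinant $\epsilon^{-1}$.
\end{proof}

Now fix $\pi_1, \pi_2$, and take $F, T, \Sigma, \sigma_1, \sigma_2$ as in Lemma \ref{lem_steinberg}. Let $\Sigma'$ be the union of $\Sigma$ and the set of places ramified over $\bQ$. Choose an ideal $\fn$, divisible exactly by the places of $\Sigma'$, such that any element congruent to $1$ modulo $\fn$ is a square at each of these places. Choose also a non-empty finite set $W$ of finite places outside $\Sigma$ which generates the narrow class group of $F$.

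We apply Lemma \ref{lem_dihedral} twice. Each time we then use Proposition \ref{prop_gee} to modify $\sigma_1$ and $\sigma_2$, prescribing the new lift at the new place and the existing local representations at the places already ramified. The first time, $L$ is the narrow ray class field of conductor $\fn$. We obtain $t_1, v_1, \theta_1$, and $v_1$ has a totally positive generator $a_1 \equiv 1 \bmod \fn$. The second time, $L$ is generated by $\sqrt{a_1}$ and the narrow ray class field of conductor $\fn v_1$, and we obtain $t_2, v_2, \theta_2$. The choices can be made so that the following hold.
\begin{itemize}
\item[(i)] The primes $t_1, t_2$ and the residue characteristics of $v_1, v_2$ are four distinct primes, none of which lies below $\Sigma'$. Moreover $t_i > q_w + 1$ for all $w \in W$.
\item[(ii)] For $i = 1, 2$, the ideal $v_i$ has a totally positive generator $a_i$ which is a square at every place of $\Sigma' \cup \{ v_{3-i} \}$.
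\end{itemize}
Let $\cA$ be the finite set of forms over $F$ of weight $2$ and trivial central character which are unramified twists of the Steinberg representation at the places of $\Sigma$, have type $\theta_i$ at $v_i$ for $i = 1, 2$, and are unramified elsewhere. (The Steinberg condition makes the non-CM condition automatic.) By construction, $\cA$ contains forms $\sigma_1 \approx \pi_1$ and $\sigma_2 \approx \pi_2$.

\begin{proposition}\label{prop_large}
For every $\sigma \in \cA$, every prime $p$ and every $\iota : \overline{\bQ}_p \to \bC$, the representation $\rbar = \rbar_{\sigma, \iota}$ is large.
\end{proposition}

\begin{proof}
By (i) we can choose $i$ with $t_i \neq p$ and $v_i \nmid p$. Then $\rbar|_{G_{F_{v_i}}}$ is irreducible, and the projective image of $I_{v_i}$ has prime order $t_i > 2n+2 > 5$. By Dickson's classification, the projective image of $\rbar$ is dihedral, or is conjugate to $\PSL_2(\bF_{p^a})$ or $\PGL_2(\bF_{p^a})$. In the last two cases $t_i$ divides $p^a \pm 1$, so $p^a > 2n+1$ and we are done.

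Suppose that it is dihedral, and let $L/F$ be the quadratic extension corresponding to the subgroup of rotations. The place $v_i$ is unramified in $L$ because $t_i$ is odd, and is not split because $\rbar|_{G_{F_{v_i}}}$ is irreducible.

We claim that $L/F$ is unramified at each finite place $v \notin \Sigma' \cup \{ v_1, v_2 \}$. Only the case $v \mid p$ needs an argument. Then $p \geq 7$, the field $F_v$ is unramified over $\bQ_p$, and $r_{\sigma, \iota}|_{G_{F_v}}$ is crystalline with weights $\{0, 1\}$ and determinant $\epsilon^{-1}$. The projective image of $\rbar$ has order prime to $p$, so that of $I_v$ is cyclic. If $v$ ramified in $L$, this cyclic group would contain a reflection and so have order $2$. But by \cite[Th\'eor\`eme 5.3]{FL82}, the ratio of the two characters of $\rbar|_{I_v}$ is $\omega_f^s$, where $\omega_f$ is a fundamental character of some level $f$ and $s = \sum_{j=0}^{f-1} \pm p^j$. As $0 < |2s| < p^f - 1$, this ratio has order greater than $2$. The claim follows.

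Let $\eta$ be the idele class character of $L/F$. By the claim and (ii), $\eta_v(a_i) = 1$ for all places $v \neq v_i$. On the other hand $\eta_{v_i}(a_i) = -1$, since $v_i$ is inert. This contradicts the product formula.
\end{proof}

\begin{proposition}\label{prop_connected}
Let $\cA = \cA_1 \sqcup \cA_2$ be a partition into non-empty subsets. Then there are $\sigma \in \cA_1$, $\sigma' \in \cA_2$, a prime $p$ and an isomorphism $\iota : \overline{\bQ}_p \to \bC$ such that $\rbar_{\sigma, \iota} \cong \rbar_{\sigma', \iota}$.
\end{proposition}

\begin{proof}
Let $\cD$ be the quaternion algebra over $F$ ramified exactly at $\Sigma \cup \{ v_1, v_2 \}$ and the infinite places; it exists by Lemma \ref{lem_steinberg}(2). Put $\cD_f = \cD \otimes_F \bA_F^\infty$, and let $U \subset \cD_f^\times$ be the product of the centre and the unit group of a completed maximal order. The residue field of this order at $v_i$ is $\bF_{q_{v_i}^2}$, so $\theta_1\theta_2$ defines a character $\theta$ of $U$, trivial on the centre. Let $\mathcal{M}(\theta)$ be the space of functions $f : \cD^\times \backslash \cD_f^\times \to \bC$ with $f(gu) = \theta(u) f(g)$ for all $u \in U$.

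An irreducible representation of $\cD_{v_i}^\times$ contains $\theta_i$ if and only if its Jacquet--Langlands transfer has type $\theta_i$ \cite[\S 56]{BH06}; in particular it is not a character. The systems of eigenvalues of the Hecke operators $T_w$ ($w \notin \Sigma \cup \{v_1, v_2\}$) on $\mathcal{M}(\theta)$ are therefore exactly those of the members of $\cA$.

Let $g_1, \dots, g_h$ represent $\cD^\times \backslash \cD_f^\times / U$. The finite groups $(\cD^\times \cap g_j U g_j^{-1})/F^\times$ have no element of order $t_i$, because $\zeta_{t_i} + \zeta_{t_i}^{-1} \notin F$ by (i). So $\theta$ is trivial on them, and evaluation at the $g_j$ identifies $\mathcal{M}(\theta)$ with $\bC^h$. The standard basis is orthogonal for the Petersson product, and the $T_w$ are self-adjoint.

The $(j, l)$ entry of $T_w$ is a sum of values of $\theta$, with one term for each of the $q_w + 1$ Hecke translates of $g_j$ that lies in $\cD^\times g_l U$. For $w \in W$ this sum has fewer than $\min(t_1, t_2)$ terms, and so it is non-zero unless it is empty. Indeed, write it as $\sum_{a=0}^{t_1 - 1} \zeta_{t_1}^a c_a$, where each $c_a$ is a sum of $t_2$th roots of unity. If it vanishes, then all the $c_a$ are equal, and hence zero, as one of them is an empty sum. But $c_a$ is congruent to its number of terms modulo $1 - \zeta_{t_2}$, so every $c_a$ is empty.

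Let $E \subset \bC$ be a number field containing the values of $\theta$ and all the Hecke eigenvalues, and let $\bT \subset M_h(\cO_E)$ be the $\cO_E$-algebra generated by all the $T_w$. Each $\sigma \in \cA$ gives a homomorphism $\bT \to \cO_E$, and the corresponding closed subsets cover $\Spec \bT$. If two of these subsets meet, then the two forms are congruent modulo a prime of $\cO_E$, and have isomorphic residual representations for a suitable $\iota$. It is therefore enough to prove that $\Spec \bT$ is connected.

Let $e \in \bT$ be an idempotent. For each embedding $\tau : E \to \bC$, the matrix $\tau(e)$ is a polynomial in the commuting self-adjoint operators $T_w$ on $\mathcal{M}(\tau\theta)$, so it is an orthogonal projection. All conjugates of a diagonal entry $e_{jj}$ thus lie in $[0, 1]$. The algebraic integer $e_{jj}(1 - e_{jj})$ then has all its conjugates in $[0, 1/4]$, so it is zero. It follows that the projection $e$ fixes or kills each basis vector. In other words, $e$ is multiplication by a function $\mathbf{e} : \cD^\times \backslash \cD_f^\times / U \to \{0, 1\}$.

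Let $w \in W$. Since $e$ commutes with $T_w$, we have $\mathbf{e}(g_j) = \mathbf{e}(g_l)$ whenever the $(j, l)$ entry of $T_w$ is non-zero. By the description of these entries, $\mathbf{e}$ takes the same value at any point as at its Hecke translates at $w$. Hence $\mathbf{e}$ is right invariant under $\cD_w^\times$. By strong approximation, it then factors through the reduced norm to a function on the narrow class group of $F$. This function is invariant under the classes of all $w \in W$, so it is constant. Thus $e$ is $0$ or $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_equivalent}]
Partition $\cA$ according to whether or not $\Sym^{n-1}\sigma$ exists. We must show that one of the two parts is empty. By Proposition \ref{prop_connected}, it suffices to prove that $\sigma \approx \sigma'$ whenever $\sigma, \sigma' \in \cA$ satisfy $\rbar_{\sigma, \iota} \cong \rbar_{\sigma', \iota}$ for some $\iota : \overline{\bQ}_p \to \bC$. This residual representation is large, by Proposition \ref{prop_large}.

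If $p \notin T$, then $p > 2n+2$, and the components of $\sigma$ and $\sigma'$ above $p$ are unramified or supercuspidal. Proposition \ref{prop_blggt} applies.

If $p \in T$, then $\Sigma$ contains every place above $p$. Make a soluble totally real base change which trivializes the unramified quadratic twists at $\Sigma$ and kills the ramification at $v_1$ and $v_2$. Both forms are then Steinberg above $\Sigma$ and unramified elsewhere, and Theorem \ref{thm_lifting} applies in both directions.
\end{proof}

This proves Theorem \ref{thm_one_all}. Together with Theorem \ref{thm_seed}, it gives Theorem \ref{thm_main}.

\end{document}
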